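\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Av}{\mathbb E}
\newcommand{\bg}{\bar g}
\newcommand{\bb}{\bar b}
\newcommand{\bL}{\bar L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\bRic}{\overline{\Ric}}
\newcommand{\bRm}{\overline{\Rm}}

\title{Rigidity of ancient cylindrical Ricci flows\\ with dominant linear mode}
\author{Claude}
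\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study noncollapsed ancient Ricci flows asymptotic to the round cylinder $\R^k\times S^{n-k}$. For every $k\ge1$ and $n-k\ge9$, we classify the solutions that approach the cylinder exponentially in logarithmic time. Apart from the cylinder itself, the only one is the product of the Bryant soliton with $\R^{k-1}$. We assume no sign of the curvature, no curvature bound uniform in time, no symmetry and no self-similarity. The proof constructs a distance-nonincreasing harmonic map heat flow into the model and establishes an averaged identity that forces it to be an isometry.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection*{Background and motivation}
Singularity analysis for Ricci flow requires a description of the ancient solutions with a given tangent flow at backward infinity. When the tangent shrinker is smooth and compact, the whole manifold is close to it at early times. In that setting Choi--Lai \cite{CL} parametrized the exponentially convergent solutions, and Li \cite{Li} proved an exponential--neutral dichotomy and parametrized the principal slow solutions. Li proposes noncompact tangent shrinkers as the next case to study.

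The basic noncompact shrinkers are the cylinders $\R^k\times S^{n-k}$. Here an ancient solution may contain regions that are never close to the shrinker, and linearization at the cylinder does not describe them. For mean curvature flow, the avoidance principle reaches these regions, and Bamler--Lai \cite{BLmcf} classified all ancient cylindrical flows; see also Choi--Haslhofer \cite{CH}. For Ricci flow, classification results have mostly relied on positive curvature. This is the case in the work of Brendle \cite{Br1,Br2}, Brendle--Naff \cite{BN} and Hebbar \cite{He}, where $k=1$.

Two recent papers are closest to ours. Bamler--Lai \cite{BL} showed that a nontrivial ancient cylindrical Ricci flow has either a dominant linear mode, which decays exponentially in logarithmic time, or a dominant quadratic mode, which decays slowly. In the linear case they proved that the flow is exponentially asymptotic to $\mathrm{Bry}^{n-k+1}\times\R^{k-1}$ away from the tip set, where $\mathrm{Bry}$ denotes the Bryant soliton. They identified the flow with this product when its curvature operator is nonnegative, and explained that the lack of a comparison principle prevents the same conclusion in general. Chan--Lai \cite{ChL} removed the curvature assumption for steady gradient solitons with $k=1$, using the positive mass theorem.

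\subsection*{Classification of exponentially convergent solutions}
Ancient flows $(M^n,g(t))_{t<T_0}$ are assumed to be connected and complete, with bounded curvature on compact time intervals. As in \cite{Li}, \emph{noncollapsed} means that the pointed Nash entropy is bounded below, uniformly over all base points and scales. Following \cite{BL}, a flow is \emph{asymptotic to $\R^k\times S^{n-k}$} if $(M,|t|^{-1}g(t),x)$ converges smoothly to this cylinder as $t\to-\infty$, for some fixed $x$.

By \cite[Theorem~1.1]{BL}, in a suitable gauge the rescaled metric is then $g_{\rm cyl}+u_s$, with $s=-\log|t|$, and there are three possibilities. The flow may be the shrinking cylinder. It may have \emph{dominant linear mode}, meaning that $e^{-s/2}u_s$ converges to $g_{S^{n-k}}$ times a nonzero linear function on $\R^k$. Otherwise it has \emph{dominant quadratic mode}, and $u_s$ has size $|s|^{-1}$.

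\begin{theorem}[Rigidity of the linear mode]\label{thm:main}
Let $k\ge1$ and $n-k\ge9$. Every noncollapsed ancient Ricci flow asymptotic to $\R^k\times S^{n-k}$ with dominant linear mode is, after parabolic rescaling, isometric to $\mathrm{Bry}^{n-k+1}\times\R^{k-1}$.
\end{theorem}

In particular, such a flow lives on $\R^n$, splits off $\R^{k-1}$, and is a steady soliton with bounded nonnegative curvature operator. The following consequence is the cylindrical counterpart of the exponential parametrization in \cite{CL,Li}.

\begin{corollary}[Exponential classification]\label{cor:main}
Let $k\ge1$ and $n-k\ge9$. Consider the germs at $t=-\infty$ of noncollapsed ancient flows asymptotic to $\R^k\times S^{n-k}$ that do not have dominant quadratic mode. Modulo diffeomorphisms, parabolic rescaling and time translation, there are exactly two: the shrinking cylinder and $\mathrm{Bry}^{n-k+1}\times\R^{k-1}$.
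\end{corollary}

The bound on $n-k$ does not depend on $k$, so in each dimension at most seven cylinders are left out. We do not settle the cases $2\le n-k\le8$, and we do not treat the quadratic mode.

\subsection*{Flows with a Bryant end}
Put $m=n-k\ge2$ and $l=k-1$. Let $N=N_0\times\R^l$, where $N_0$ is the Bryant soliton of dimension $m+1$. Write $\bg$ for the product metric, $r$ for the distance to the tip in $N_0$, and $\bar y$ for the coordinates of $\R^l$. We normalize the potential $\bb=\bb(r)$ by
\begin{equation}\label{eq:bryant}
 \bRic=\nabla^2\bb,\qquad \bar R+|\nabla\bb|^2=1,\qquad \bb(0)=0.
\end{equation}

\begin{definition}\label{def:end}
An ancient flow \emph{has a Bryant end} if there are an open set $\mathcal U\subset M\times(-\infty,T_0)$, a smooth map $\Pi:\mathcal U\to N$ and positive constants $Y_0,C_j,c_j$ with the following properties. Each $\Pi(\cdot,t)$ is a diffeomorphism onto $\{r>Y_0\}$, and
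\begin{equation}\label{eq:end}
 \partial_t\Pi=-\nabla\bb\circ\Pi,\qquad
 |\nabla^j(\Pi_*g(t)-\bg)|\le C_je^{-c_jr}\quad(j\ge0).
\end{equation}
\end{definition}

The theorem of Bamler--Lai \cite[Theorem~1.3]{BL}, written in the frame of the soliton, states that a flow with dominant linear mode has a Bryant end after parabolic rescaling. Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:main} follow from the next result.

\begin{theorem}[Uniqueness of the filling]\label{thm:filling}
If $m\ge9$ and $l\ge0$, every noncollapsed ancient Ricci flow with a Bryant end is isometric to the steady flow on $N$.
\end{theorem}

Nothing is assumed about the topology of the complement of $\mathcal U$. When $l\ge1$ this region is noncompact. It could contain a periodic array of nonstandard pieces, and these could change with time.

\subsection*{The comparison map and the averaged identity}
The first step is a one-sided substitute for the avoidance principle, valid for all $m\ge2$. We construct a harmonic map heat flow $F:M\to N$ that is asymptotic to $\Pi$ and satisfies
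\[
 D:=I-\mathrm dF\,\mathrm dF^{T}\ge0.
\]
The map need not be a local diffeomorphism. The use of harmonic map heat flow to propagate Lipschitz bounds comes from Lee--Tam \cite{LT} and Lee--Wan \cite{LW}; see Flower--Lee--Schulze \cite{FLS} for maps between two Ricci flows.

Suppose that $D$ fails to be small at arbitrarily early times. We then average over $\R^l$ and time, and normalize by the number of unit cells in which $D$ is not small. In the resulting average $\Av$, the flow satisfies the steady soliton equation. This step is in the spirit of the relative entropy of Deruelle--Schulze \cite{DS} and the local energy method of Gallay--Slijep\v cevi\'c \cite{GS}.

Next we pair the equation for $D$ with $\bg-2\bRic$. For this multiplier the boundary terms at infinity cancel, and we obtain
\[
 \Av\bigl[\ip{\bg-2\bRic}{\Gamma}-\mathcal Q(D)\bigr]=0,\qquad
 \Gamma^{ab}=\ip{\nabla\mathrm dF^a}{\nabla\mathrm dF^b}.
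\]
Here $\mathcal Q$ is an explicit quadratic form that involves only the Bryant factor. This is why $l$ is unrestricted. A Hardy-type inequality absorbs $\mathcal Q$ when $m\ge9$, without any smallness of $D$, and gives a contradiction.

\subsection*{Organization of the paper}
Section~\ref{sec:bryant} proves the inequalities on the Bryant soliton. Section~\ref{sec:map} constructs the comparison map, and Section~\ref{sec:cells} localizes its failure to be an isometry. Section~\ref{sec:average} defines the average and derives the soliton equation. Section~\ref{sec:proof} proves the averaged identity and Theorem~\ref{thm:filling}.

\section{The Bryant soliton}\label{sec:bryant}
In this section we estimate the quadratic form $\mathcal Q$. The metric of $N_0$ is $\mathrm dr^2+\varphi(r)^2g_{S^m}$, and we put $P=|\nabla\bb|^2$. We use the following standard facts \cite[Chapter~1]{Chow}. The sectional curvature is positive, $\varphi$ is increasing and concave, and all derivatives of the curvature are bounded. As $r\to\infty$, the curvature tends to zero, the injectivity radius tends to infinity, and
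\begin{equation}\label{eq:asym}
 P\to1,\qquad \varphi\varphi_r\to m-1.
\end{equation}
On $N$ let $\mathrm d\bar\mu=e^{\bb}\mathrm dV$ and $\bL=\Delta+\nabla_{\nabla\bb}$. Write $\bRm(h)_{ab}=\bar R_{acbd}h^{cd}$, so that $\bRm(\bg)=\bRic$. The soliton equation gives, for every function $u$,
\begin{equation}\label{eq:commute}
 \bL\bb=1,\qquad \dv_{\bar\mu}\nabla^2u=\nabla\bL u,\qquad
 (\bL+2\bRm)\nabla^2u=\nabla^2\bL u.
\end{equation}

\subsection{The Ricci eigenvalues}
Let $\alpha$ and $\gamma$ be the spherical and radial Ricci eigenvalues of $N_0$. A prime denotes differentiation with respect to $\bb$. With $\eta=\varphi_r/\varphi$, we have
\[
 \alpha=\eta\sqrt P,\qquad P'=2\gamma,\qquad m\alpha+\gamma+P=1.
\]
Put $e=\alpha-\gamma$ and $\kappa=m\alpha e/(P\gamma)$. The contracted Bianchi identity reads $\gamma'-m\alpha e/P=-\gamma$. Hence
\begin{equation}\label{eq:ode}
 \gamma'=-(1-\kappa)\gamma,\qquad \alpha'=-\frac{(1+\kappa)\gamma}{m},\qquad
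 e\eta^2=\frac{\kappa\alpha\gamma}{m}.
\end{equation}

\begin{lemma}\label{lem:kappa}
We have $0\le\kappa\le1$ and $0<\gamma\le\alpha\le1/(m+1)$.
\end{lemma}
\begin{proof}
Since $(\log\varphi)'=\alpha/P$, equation \eqref{eq:ode} gives
\[
 (\varphi^{m+1}e)'=(1-1/m)\gamma\varphi^{m+1}.
\]
Thus $e>0$ for $r>0$. At the tip $\alpha=\gamma=1/(m+1)$, and $\varphi^2$ and $P$ vanish to first order in $\bb$. Integration then gives $\kappa\to(m-1)/(m+3)<1$ as $r\to0$. At a point where $\kappa=1$, we have $\gamma'=0$, $e'=\alpha'<0$ and $P'>0$, so $\kappa'<0$. Therefore $\kappa$ never reaches $1$. Finally, $\alpha$ is decreasing by \eqref{eq:ode}.
\end{proof}

\subsection{The quadratic form}
For a symmetric tensor $D$, write $\nabla^2_D=D^{ab}\nabla_a\nabla_b$ and define
\begin{equation}\label{eq:Q}
 \mathcal Q(D)=\ip{(I-2\bRic)D}{\bRm(D)}-\ip{\nabla_D^2\bRic}{D}.
\end{equation}
This depends only on the block $D_0$ of $D$ tangent to $N_0$.

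\begin{proposition}\label{prop:Q}
If $m\ge4$, then $\mathcal Q(D)\le\alpha|D_0|^2$.
\end{proposition}
\begin{proof}
By continuity we may assume $r>0$. Let $x$, $c$ and $S$ be the radial, mixed and spherical blocks of $D_0$, and put $s=\tr S$. Then $|D_0|^2=x^2+2|c|^2+|S|^2$. The radial sectional curvature is $\gamma/m$, and the spherical one is $K=(\alpha-\gamma/m)/(m-1)$. The first term of \eqref{eq:Q} equals
\[
 \frac{2\gamma}{m}(1-\alpha-\gamma)(xs-|c|^2)+(1-2\alpha)K(s^2-|S|^2).
\]
On $N_0$ we have $\bRic=\alpha\bg-e\,\mathrm dr^2$, $\nabla\mathrm dr=\eta(\bg-\mathrm dr^2)$ and $\eta_r=-\gamma/m-\eta^2$. Differentiating twice gives
\begin{align*}
 \ip{\nabla^2_D\bRic}{D}={}&\gamma_{rr}x^2+(\alpha_{rr}+\alpha\gamma'+2e\eta^2)xs+\alpha\alpha's^2\\
 &-2e\eta^2|S|^2+\Bigl(\frac{2e\gamma}{m}+4e\eta^2-4\alpha e'\Bigr)|c|^2.
\end{align*}
The two components of $(\bL+2\bRm)\bRic=0$ are
\[
 \gamma_{rr}+(1-\gamma)\gamma'=-2me\eta^2-2\alpha\gamma,\qquad
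 \alpha_{rr}+(1-\gamma)\alpha'=2e\eta^2-2\alpha^2+\frac{2e\gamma}{m}.
\]
With \eqref{eq:ode}, it follows that $\mathcal Q=a_1x^2+2a_2xs+a_3s^2+a_4|S|^2+a_5|c|^2$, where
\begin{align*}
 a_1&=2(1+\kappa)\alpha\gamma-(1-\kappa)(1-\gamma)\gamma,\\
 2a_2&=2\alpha^2+(1-\kappa)\alpha\gamma+\frac{\gamma}{m}\bigl[(1-\kappa)(1-\gamma)-4(1+\kappa)\alpha+2\gamma\bigr],\\
 a_3&=\frac{(1+\kappa)\alpha\gamma}{m}+(1-2\alpha)K,\qquad
 a_4=\frac{2\kappa\alpha\gamma}{m}-(1-2\alpha)K,
\end{align*}
and $a_5\le4\alpha e'\le4\alpha\gamma\le2\alpha$. Lemma~\ref{lem:kappa} gives $a_2\ge\alpha^2-4\alpha\gamma/m\ge0$ and $a_3\ge0$. We may therefore apply $2xs\le mx^2+|S|^2$ and $s^2\le m|S|^2$. The resulting coefficients of $x^2$ and $|S|^2$ are
\begin{align*}
 a_1+ma_2&=m\alpha^2+\gamma^2-\tfrac12(1-\kappa)\gamma P,\\
 a_2+ma_3+a_4&=\alpha-\alpha e-\frac{(1+\kappa)\gamma P}{2m}.
\end{align*}
Both are at most $\alpha$.
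\end{proof}

The next inequality determines the range of dimensions.

\begin{lemma}\label{lem:nine}
If $m\ge9$ and $\vartheta=(m+1)\alpha\in(0,1]$, then
\[
 4(1+\sqrt P)^2\le\tfrac{29}{30}(2-\vartheta)(m+1-2\vartheta).
\]
\end{lemma}
\begin{proof}
Since $P\le1-m\alpha\le1-\frac9{10}\vartheta$, the left side is at most $6+12P\le18-\frac{54}5\vartheta$. The right side is at least $\frac{29}{30}(2-\vartheta)(10-2\vartheta)\ge20-14\vartheta+2\vartheta^2-\frac23$. The difference is at least $2(\vartheta-\frac45)^2+\frac4{75}$.
\end{proof}

\section{The comparison map}\label{sec:map}
From now on $(M,g(t))$ is a noncollapsed ancient flow with a Bryant end. In this section $m\ge2$ is arbitrary. We translate time so that $T_0>0$ and work on $t\le0$. Constants may depend on the flow, but not on the point or the time.

Write $\Box=\partial_t-\Delta$, and regard $r,\bb,\bar y$ as functions on $\mathcal U$ through $\Pi$. For large $Y$, the set $\{\bb\ge Y\}$ is complete and has a collar in $\mathcal U$, by \eqref{eq:end}. It is therefore closed in $M$, with boundary $\{\bb=Y\}$. We call its complement the \emph{core}. The scalar curvature of $M$ satisfies $R\ge0$ by \cite{Chen}.

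\subsection{Preservation of the Lipschitz bound}
For $0<\lambda\le1$, consider maps into $N_0$ or $N$ that solve
\begin{equation}\label{eq:hmhf}
 \partial_tF=\tau_{g(t)}(F)-\lambda\nabla\bb\circ F,
\end{equation}
where $\tau$ is the tension field. This is harmonic map heat flow into the steady flow of $\lambda^{-1}\bg$, written in the frame of that soliton. Put $A=\mathrm dF\,\mathrm dF^T$ and $\Gamma^{ab}=\ip{\nabla\mathrm dF^a}{\nabla\mathrm dF^b}$. In the Bochner formula, the Ricci curvature of the domain cancels against $\partial_tg$. With the pullback connection and $\{X,Y\}=XY+YX$, this leaves
\begin{equation}\label{eq:A}
 \Box A=-2\Gamma-\{\bRm(\lambda I-A),A\},\qquad
 \Box(\bb\circ F)=-\lambda+\ip{\bRic}{\lambda I-A}\le0.
\end{equation}

\begin{lemma}\label{lem:lip}
Suppose a smooth map $M\to N_0$ has bounded derivatives and satisfies $A\le\lambda I$ at time $-T$. Then the solution of \eqref{eq:hmhf} exists on $[-T,0]$ and satisfies $A\le\lambda I$.
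\end{lemma}
\begin{proof}
Both manifolds have bounded geometry on this interval. The solution therefore exists as long as $\mathrm dF$ stays bounded; see \cite{CZ}. Let $\nu$ be the largest eigenvalue of $A$. Nonnegative sectional curvature gives $\bRm(A)\le\nu\bRic$. By \eqref{eq:A}, $\Box\nu\le C\nu(\nu-\lambda)_+$ in the barrier sense. The maximum principle gives $\nu\le\lambda$.
\end{proof}

\subsection{A barrier on the end}
We have no estimates in the core. In the next lemma a Lipschitz bound takes the place of a boundary condition. Fix a small $\theta\le\min\{c_0,c_1,1/20\}$.

\begin{lemma}\label{lem:barrier}
For every $\Lambda$ there is $K$ such that the following holds for all large $Y$ and all $T$. Let $w\ge0$ be bounded and continuous on $\{\bb\ge Y,\ -T\le t\le t_1\}$, with $w=0$ at time $-T$. Suppose that $\partial_rw\ge-\Lambda$ and that, in the barrier sense where $w>0$,
\[
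 \Box w\le\tfrac\theta4w+\Lambda\bigl(1+(t+T)^{-1/2}\bigr)e^{-\theta\bb}.
\]
Then $w\le2Ke^{-\theta(\bb-Y)}$.
\end{lemma}
\begin{proof}
By \eqref{eq:end}, $\Box e^{-\theta\bb}\ge\frac34\theta e^{-\theta\bb}$ on $\{\bb\ge Y\}$. For large $K$, the function
\[
 \Xi=K\bigl(2-e^{-\sqrt{t+T}}\bigr)e^{-\theta(\bb-Y)}
\]
is thus a supersolution, and $\partial_r\Xi<-\Lambda-1$ on $\{\bb=Y\}$. So $w-\Xi$ increases strictly in the inward direction along this boundary. The maximum principle for bounded subsolutions gives $w\le\Xi$.
\end{proof}

\subsection{Construction of the ancient map}
\begin{theorem}[Comparison map]\label{thm:map}
There are a smooth map $F=(F_0,y):M\times(-\infty,0]\to N$ solving \eqref{eq:hmhf} with $\lambda=1$, and a smooth function $b$, such that
\begin{equation}\label{eq:sharp}
 D:=I-A\ge0,\qquad \Box b=-1,\qquad |\nabla b|\le1.
\end{equation}
On the end, $F$ and $b$ differ from $\Pi$ and $\bb$ by $O(e^{-\theta\bb})$ in $C^1$. In the core, $b$ and $B:=\bb\circ F$ are bounded above.
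\end{theorem}
\begin{proof}
We solve from time $-T$ and let $T\to\infty$. The initial map has to be constant near the core and almost equal to $\Pi$ at $r\approx T$. Taking $\lambda$ slightly less than one makes room for both requirements.

\emph{The initial map.}
Fix a large $Y$ and put $\lambda=1-8(Y+c_0^{-1})/T$ and $\lambda_1=\lambda(1-T^{-2})$. Define $f=\min\{f_1,f_2\}$, where
\[
 f_1(r)=\sqrt\lambda\int_0^r\bigl(1-e^{-c_0(s-Y)}\bigr)_+\dd s,\qquad
 \varphi(f_2(r))=\sqrt{\lambda_1}\,\varphi(r).
\]
Concavity of $\varphi$ gives $(\partial_rf_2)^2\le\lambda_1$. For $Y\le r\le\sqrt T$, \eqref{eq:asym} gives
\[
 \varphi(f_1)^2\le\varphi(r-1)^2\le\Bigl(1-\frac1{2r}\Bigr)\varphi(r)^2,
\]
so $f=f_1$ there when $T$ is large. For $r\ge\sqrt T$ we have $C_0e^{-c_0r}\le T^{-2}$. In both ranges,
\begin{equation}\label{eq:slack}
 \max\bigl\{(\partial_rf)^2,\ \varphi(f)^2/\varphi(r)^2\bigr\}\le\lambda(1-C_0e^{-c_0r}).
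\end{equation}
By \eqref{eq:asym}, as $r\to\infty$ and uniformly in $T$,
\[
 r-f_2=(1+o(1))(1-\lambda_1)r,\qquad \bb-\bb(f_2)=(1+o(1))(1-\lambda_1)\bb.
\]
The choice of $\lambda$ now gives $f=f_2$ for $r\ge T/2$. Hence there are $\epsilon_T\to0$ such that
\begin{equation}\label{eq:initial}
 \lambda^{-1}\bb(f)\ge\Bigl(1-\frac{\epsilon_T}T\Bigr)\bb-T\mathbf 1_{\{\bb\le T/2\}},\qquad
 \lambda^{-1}\bb(f)\ge\Bigl(1-\frac CT\Bigr)\bb-C.
\end{equation}
Since $f$ is nondecreasing, mollifying it over $[r-T^{-1},r]$ preserves \eqref{eq:slack} and \eqref{eq:initial}. So we may take $f$ smooth.

\emph{The symmetric solution.}
Apply Lemma~\ref{lem:lip} with the Bryant flow as the domain and the radial map $r\mapsto f(r)$ as initial value. Let $S_T$ be the solution, written in the frame of the soliton, where $\Box=\partial_t-\bL$. It is $O(m+1)$-equivariant. Interior estimates give $|\nabla\mathrm dS_T|\le C(1+(t+T)^{-1/2})$. By \eqref{eq:A}, $\Box(\lambda^{-1}\bb\circ S_T)\ge-1=\Box\bb$. The maximum principle and \eqref{eq:initial} give
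\begin{align*}
 \lambda^{-1}\bb\circ S_T&\ge\bb-\frac{\epsilon_T}T(\bb+t+T)-Te^{-\frac14(\bb-T/2)-\frac3{16}(t+T)},\\
 \lambda^{-1}\bb\circ S_T&\ge\bb-\frac CT(\bb+t+T)-C\ge\tfrac12\bb-C'.
\end{align*}
A subsequential limit $S$ is equivariant and $1$-Lipschitz, so it does not increase $r$. The first inequality gives $\bb\circ S\ge\bb$. Thus $S=\pm\mathrm{Id}$ on $N_0\cong\R^{m+1}$.

\emph{The map $F_0$.}
Let $\Pi_0$ be the $N_0$-component of $\Pi$. Extend $S_T\circ\Pi_0$ at time $-T$ to $M$ by sending the remaining points to the tip. By \eqref{eq:slack} and Lemma~\ref{lem:lip}, it generates a solution $F_T$ with $A\le\lambda I$. On the end, $S_T\circ\Pi_0$ solves the same equation up to an error $C(1+(t+T)^{-1/2})e^{-\theta\bb}$.

Let $w=d(F_T,S_T\circ\Pi_0)$, and restrict to $\{\bb\ge Y'\}$. The second lower bound above shows that, for large $Y'$, the image of $S_T\circ\Pi_0$ lies where the curvature is small and the injectivity radius is large. As long as $w\le2K+1$, the second variation formula for distance then gives the differential inequality of Lemma~\ref{lem:barrier}. Also, $w$ is $3$-Lipschitz. That lemma and continuity in time yield $w\le2Ke^{-\theta(\bb-Y')}$ on $[-T,0]$. In the core, $\bb\circ F_T\le C$ by \eqref{eq:A} and the maximum principle. Let $F_0$ be a subsequential limit of $F_T$, composed with $S^{-1}$.

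\emph{The functions $b$ and $y$.}
Solve $\Box b_T=-1$ with initial value $\max\{\bb,Y\}$, extended by $Y$. Solve $\Box y_{T,i}=0$ with initial value $\bar y_i$ truncated at $\pm(\bb-Y)_+$, extended by zero. These solutions are $2$-Lipschitz. Lemma~\ref{lem:barrier} applies to $|b_T-\bb|$, and then $b_T\le C$ in the core. It also applies to $(|y_{T,i}-\bar y_i|-h_T)_+$, where
\[
 h_T=2\theta^{-1}e^{-\theta(\bb-Y)-\theta(t+T)/2}\cosh(2\theta\bar y_i).
\]
Indeed, $h_T$ is a supersolution that decreases in $r$ and dominates $|y_{T,i}-\bar y_i|$ at time $-T$. Since $h_T\to0$ locally, subsequential limits $b$ and $y$ satisfy the stated $C^0$ estimates. Interior estimates on the end give the $C^1$ estimates.

\emph{The sharp bounds.}
The tensor $\bRm(D)$ depends only on $D_0\ge0$, so it is nonnegative. By \eqref{eq:A}, the largest eigenvalue $\nu$ of $A$ satisfies $\Box\nu\le0$. Also $\Box|\nabla b|^2\le0$. Thus $(\nu-1)_+$ and $(|\nabla b|^2-1)_+$ are bounded subsolutions, and both are at most $Ce^{-\theta b}$ on all of $M$. Since $\Box e^{-\theta b}\ge\frac\theta2e^{-\theta b}$, they are at most $Ce^{-\theta b-\theta(t-t_0)/2}$ for every $t_0<t$. Letting $t_0\to-\infty$ proves \eqref{eq:sharp}.
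\end{proof}

Put $\beta=B-b$. Equation \eqref{eq:A} becomes
\begin{equation}\label{eq:D}
 \Box D=2\Gamma+2\bRm(D)-\{\bRm(D),D\},\qquad \Box\beta=\ip{\bRic}{D}.
\end{equation}

\subsection{The size of the core}
\begin{lemma}\label{lem:core}
The function $b$ is bounded below, and $|D|+|\beta|\le Ce^{-\theta b}$. For each $\rho$, the sets $\{b\le\rho,\ |y-y_0|\le\rho\}$ are compact, with volume bounded independently of $y_0$ and $t$. In particular, $F$ is proper.
\end{lemma}
\begin{proof}
Let $\nu_\tau$ be the conjugate heat kernel measure based at $(x,t)$, at time $t-\tau$. Noncollapsing gives
\begin{equation}\label{eq:heat}
 \mathrm d\nu_\tau\le C\tau^{-n/2}\mathrm dV;
\end{equation}
see \cite[Theorem~7.1]{Ba1}. The functions $b+t$ and $y_i$ solve the heat equation and are $1$-Lipschitz, so their variances are at most $2\tau$. Hence the set
\[
 \{|b-b(x,t)-\tau|\le C_*\sqrt\tau,\ |y-y(x,t)|\le C_*\sqrt\tau\}
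\]
has $\nu_\tau$-measure at least $\frac12$, for some $C_*=C_*(n)$.

Fix $Y$ so that $\{b\ge Y\}$ lies in the end. If $b(x,t)\le0$, choose $\tau\ge1$ with $b(x,t)+\tau=Y+C_*\sqrt\tau$. The set above then lies in the end, and by \eqref{eq:asym} its volume is at most $C\tau^{(1+m/2+l)/2}$. Now \eqref{eq:heat} gives $\frac12\le C\tau^{-m/4}$. This bounds $\tau$, and so bounds $b$ below. The estimates for $D$ and $\beta$ follow from Theorem~\ref{thm:map}.

Next fix a large $\tau=\tau(\rho)$. All points of $\{b\le\rho,\ |y-y_0|\le\rho\}$ give measure at least $\frac12$ to a single subset of the end, of volume at most $C(\rho)$. Since $R\ge0$, the forward heat flow does not increase the integral of a nonnegative function. Applied to the indicator function of that subset, this proves the volume bound. Compactness follows because each slice has bounded geometry and $b,y$ are Lipschitz.
\end{proof}

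\section{Localization of the defect}\label{sec:cells}
We now assume $m\ge9$. We show that the deviation from the model decays exponentially away from the places where $D$ is not small. At those places we obtain integral bounds.

\subsection{The soliton quantities}
On $M$ put $\mathrm d\mu=e^b\mathrm dV$, $L=\Delta+\nabla_{\nabla b}$ and $\partial_*=\partial_t+\nabla_{\nabla b}$. Thus $\Box=\partial_*-L$. Define
\[
 \Phi=\Ric-\nabla^2b,\qquad E=R-2\Delta b+1-|\nabla b|^2,\qquad U=\partial_*F,\qquad Z=\partial_*b.
\]
All four vanish on the model. Direct computation gives
\begin{gather}
 \Box E=2|\Phi|^2,\qquad \dv_\mu\Phi=\tfrac12\nabla E,\qquad Z=Lb-1=\tr\Phi-E,\label{eq:E}\\
 \frac{\mathrm d}{\mathrm dt}\int f\dd\mu=\int(\partial_*f-Ef)\dd\mu\label{eq:transport}
\end{gather}
for compactly supported $f$. The quantity $E-1$ is Perelman's weighted scalar curvature \cite{Pe} for the potential $-b$. Since $(\partial_t+\mathcal L_{\nabla b})g=-2\Phi$, we also have
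\begin{equation}\label{eq:U}
 \tau(F)+\mathrm dF(\nabla b)=U+\nabla\bb,\qquad
 \partial_*A=2\,\mathrm dF\,\Phi\,\mathrm dF^T+\nabla U\,\mathrm dF^T+\mathrm dF\,(\nabla U)^T.
\end{equation}
From now on, tensors on $N$ are composed with $F$ without further mention. For such a tensor $W$,
\begin{equation}\label{eq:chain}
 \partial_*W=\nabla_UW,\qquad LW=\nabla_UW+\bL W-\nabla_D^2W.
\end{equation}

\begin{lemma}\label{lem:Epos}
We have $E\ge0$.
\end{lemma}
\begin{proof}
For $\epsilon>0$ put $E_\epsilon=E+\epsilon R$. This function is bounded on compact time intervals, and $E_\epsilon\ge-2\Delta b$. Therefore
\[
 \Box E_\epsilon=2|\Ric-\nabla^2b|^2+2\epsilon|\Ric|^2\ge4c_\epsilon(\Delta b)^2\ge c_\epsilon(E_\epsilon)_-^2
\]
for some $c_\epsilon>0$. The maximum principle gives $E_\epsilon\ge-1/(c_\epsilon(t-t_0))$. Let $t_0\to-\infty$ and then $\epsilon\to0$.
\end{proof}

We will also use $\Psi=E/(1+E)\in[0,1)$. By \eqref{eq:E},
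\begin{equation}\label{eq:Psi}
 \Box\Psi\ge2(1-\Psi)^2|\Phi|^2+2|\nabla\Psi|^2.
\end{equation}

\subsection{Bad cells}
Fix a small $\epsilon_0>0$. For $z=(y_0,t_0)\in\mathbb Z^l\times\mathbb Z_{\le0}$, the \emph{cell} $\mathcal C_z$ is the set $\{|y-y_0|_\infty\le1,\ t_0-1\le t\le t_0\}$. We call $z$ \emph{bad} if $|D|\ge\epsilon_0$ somewhere in $\mathcal C_z$. With $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$, define the bounded function
\[
 \omega(y,t)=\sum_{z\text{ bad}}e^{-\theta\langle(y,t)-z\rangle}.
\]
For a large fixed $b_0$, let $\mathcal B$ be the set of points with $B\le b_0$ such that $(y,t)$ is within distance $b_0$ of a bad $z$.

\begin{lemma}\label{lem:decay}
Outside $\mathcal B$, each of $D,\beta,\nabla\mathrm dF,\Phi,E,U,Z$, and each of their derivatives, is $O(\omega e^{-3b/5})$. If $|D|<\epsilon_0$ for all $t\le t_1$, then $D=0$ for $t\le t_1$.
\end{lemma}
\begin{proof}
Where $|D|\le\epsilon_0$, the map $F$ is a local diffeomorphism, and the formula for Christoffel symbols gives $|\nabla\mathrm dF|\le C|\nabla D|$. Nonnegative sectional curvature gives $\ip{D}{\bRm(D)}\le\alpha|D|^2$. Take $q=21/20$. For small $\epsilon_0$, equation \eqref{eq:D} and Kato's inequality then yield
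\[
 \Box|D|^q\le V|D|^q,\qquad V=2q\alpha+C|D|\le0.22.
\]
Moreover, $V\to0$ uniformly as $b\to\infty$. By \eqref{eq:sharp}, $\Box e^{-ab}\ge a(1-a)e^{-ab}$ for $a>0$. Since $\Box y=0$, the function $\Xi=(\omega e^{-3b/5})^q$ satisfies $\Box\Xi\ge(0.23-C\theta)\Xi\ge V\Xi$ when $\theta$ is small. For large $C'$, the function $\Xi'=e^{-\theta b}+C'e^{-b/2}$ satisfies $\Box\Xi'\ge(V+\theta/4)\Xi'$.

We have $|D|^q\le C\Xi'$ everywhere, and $|D|^q\le C\Xi$ where $|D|\ge\epsilon_0$. The maximum principle gives
\[
 |D|^q\le C\Xi+Ce^{-\theta(t-t_0)/4}\Xi'
\]
for every $t_0<t$. Letting $t_0\to-\infty$ proves the bound for $D$. Under the hypothesis of the last assertion the term $\Xi$ is not needed, so $D=0$. The same barriers, with $q=1$ and $V=0$, bound $\beta$ through \eqref{eq:D}.

Let $(x,t)\notin\mathcal B$. Over a backward parabolic ball of fixed size about $(F(x,t),t)$, the map $(F,t)$ is a proper local diffeomorphism, hence a trivial covering. On each sheet, $F_*g$ is $C^0$-close to $\bg$ and solves the Ricci--DeTurck equation with drift $\nabla\bb$, for which $\bg$ is stationary. The standard interior estimates for this equation, and for the equation of $\beta$, bound all derivatives of $D$ and $\beta$. The other quantities are smooth expressions in these derivatives that vanish when $D$ and $\beta$ vanish identically.
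\end{proof}

\begin{lemma}\label{lem:integral}
The spacetime integrals of $1+E+|\nabla\mathrm dF|^2+|U|^2+|Z|^2+\Box\Psi$ over $\mathcal B\cap\mathcal C_z$ are bounded independently of $z$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a cutoff function of $(b,y)$. Then $|\nabla\zeta|+|\Box\zeta|\le C$, and its support has bounded volume by Lemma~\ref{lem:core}. For any smooth $f$,
\[
 \frac{\mathrm d}{\mathrm dt}\int\zeta^2f\dd V
 =\int\bigl(\zeta^2\Box f+f\Box\zeta^2-2\ip{\nabla\zeta^2}{\nabla f}-R\zeta^2f\bigr)\dd V.
\]
The choice $f=1$ bounds $\iint R\zeta^2$. Each of the bounded functions $f=\tr D$, $1-|\nabla b|^2$ and $\Psi$ satisfies $|\nabla f|^2\le C\Box f$. So $\iint\zeta^2\Box f$ is bounded for each of them. It remains to note that $\Box\tr D\ge2|\nabla\mathrm dF|^2$ and $\Box(1-|\nabla b|^2)=2|\nabla^2b|^2$, and to use the definitions of $E,U,Z$.
\end{proof}

For a lower bound we use Bamler's $\epsilon$-regularity theorem \cite[Propositions~12.1 and~14.1]{Ba2}, in the following form. For each lower bound on the Nash entropy there is $\epsilon>0$ with this property. Suppose functions $u^1,\dots,u^n$ satisfy
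\begin{equation}\label{eq:split}
 \int_{\epsilon s^2}^{s^2/\epsilon}\!\!\int\bigl(s^{-1}|\Box u^i|+s^{-2}|\ip{\nabla u^i}{\nabla u^j}-\delta^{ij}|\bigr)\dd\nu_\tau\dd\tau\le\epsilon
\end{equation}
for the conjugate heat kernel based at $(x,t)$. Then $|\Rm|\le(\epsilon s)^{-2}$ on the backward parabolic ball of radius $\epsilon s$ about $(x,t)$. This result and \eqref{eq:heat} hold for complete flows with bounded curvature on compact time intervals; see the appendix of \cite{Ba3}.

\begin{lemma}\label{lem:lower}
There is $c>0$ such that, if $|D|(x,t)\ge\epsilon_0$ and $p=F(x,t)$, then
\[
 \int_{t-1}^t\int_{\{d(F,p)\le1\}}|D|^2\dd V\dd t'\ge c.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:core}, $\bb(p)\le C$ and the domain of integration has bounded volume. Choose $u^i\in C_c^\infty(B(p,1))$ with bounded derivatives and with orthonormal differentials at $p$. For a function $w$ on $N$ with bounded derivatives, \eqref{eq:chain} gives $|\Box w|\le C$. Applying this to a function comparable to $\min\{1,d(\cdot,p)^2\}$, we find
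\[
 \int\min\{1,d(F,p)\}\dd\nu_\tau\le C\sqrt\tau.
\]
By \eqref{eq:heat}, the left side of \eqref{eq:split} for the functions $u^i\circ F$ is at most $C(\epsilon)s+C(\epsilon,s)\iint|D|$. Fix $s$ small. If the integral in the statement is small enough, then \eqref{eq:split} holds and the curvature is bounded near $(x,t)$. Interior estimates for $F$ then give $|D|\ge\epsilon_0/2$ on a parabolic ball of definite size. By noncollapsing, this ball has definite volume.
\end{proof}

\section{The averaged soliton equation}\label{sec:average}
Suppose there are bad indices $z_j=(y_j,t_j)$ with $t_j\to-\infty$. We keep this assumption until the proof of Theorem~\ref{thm:filling}, where it leads to a contradiction.

\subsection{The average}
Put $\delta_j=|t_j|^{-1/2}$ and
\[
 \chi_j^0(y,t)=e^{-\delta_j\langle(y,t)-z_j\rangle},\qquad
 \mathcal N_j=\sum_{z\text{ bad}}\chi_j^0(z)\ge e^{-1}.
\]
Cut off $\chi_j^0$ between the distances $|t_j|/4$ and $|t_j|/2$ from $z_j$. This gives a compactly supported function $\chi_j$ with $|\partial_t\chi_j|+|\partial_y\chi_j|\le C\delta_j\chi_j^0$. Along a fixed nonprincipal ultrafilter, define
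\[
 \Av[f]=\lim_j\mathcal N_j^{-1}\iint f\chi_j\dd\mu\dd t.
\]
The cutoff removes only $o(1)$ from the sum $\mathcal N_j$. Lemma~\ref{lem:lower} therefore gives
\begin{equation}\label{eq:positive}
 \Av[|D|^2]>0.
\end{equation}

Call a function or vector field \emph{tame} if it is supported in some set $\{B\le\rho\}$, is $O(\omega^{1/2})$ outside $\mathcal B$, and has uniformly bounded $L^1$ norms on the sets $\mathcal B\cap\mathcal C_z$. Since $\omega^{1/2}\le\sum_{z\text{ bad}}e^{-\theta\langle(y,t)-z\rangle/2}$, a tame $f$ satisfies $\iint|f|\chi_j^0\dd\mu\dd t\le C\mathcal N_j$ for large $j$.

All integrations by parts below are performed for fixed $j$. When a derivative falls on $\chi_j$ and the other factor is tame, the term is $O(\delta_j)$. By \eqref{eq:transport}, for a tame vector field $X$ and a bounded tame function $f$,
\begin{equation}\label{eq:rules}
 \Av[\dv_\mu X]=0,\qquad \Av[\partial_*f]=\Av[Ef].
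\end{equation}
Let $W$ be a tensor on $N$ that is independent of $\bar y$ and vanishes for large $\bb$. Combining \eqref{eq:rules} with \eqref{eq:chain} gives
\begin{equation}\label{eq:adjoint}
 \Av\ip{W}{\Box f}=\Av\ip{EW-2\nabla_UW-\bL W+\nabla_D^2W}{f}.
\end{equation}
This holds for $f=D,\beta,\Psi$, and also for $f=E$ if $W$ vanishes on $\{\bb\le b_0\}$.

The second rule in \eqref{eq:rules} also holds for certain functions that are not tame.

\begin{lemma}\label{lem:volume}
If $w\in C_c^\infty(N_0)$, then $\Av[\nabla_Uw]=\Av[Ew]$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:transport} to $w\chi_j$. Since $wU$ is tame, it suffices to show that $\iint w\,\partial_t\chi_j\dd\mu\dd t=o(\mathcal N_j)$, where $\partial_t\chi_j$ is the partial derivative at fixed $y$.

Over a unit cube in $(y,t)$ that is far from all bad indices, $F$ is a covering of $N_0$ times the cube. It has one sheet, since $F$ is $C^1$-close to $\Pi$ far out. Over such a cube, $F_*\mu=(1+O(\omega))\bar\mu$. Over any other unit cube, both measures have bounded mass on the support of $w$. Hence replacing $F_*\mu$ by $\bar\mu$ changes the integral by $O(\delta_j\mathcal N_j)$. The integral against $\bar\mu$ is zero.
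\end{proof}

For large $\rho$, choose a function $u=u(\bb)$ with $0\le u'\le1$, with $u'=1$ on $\{\bb\le\rho\}$ and $u'=0$ on $\{\bb\ge\rho+1\}$, and with derivatives bounded uniformly in $\rho$. Put $v=\bL u$. Then $v=1$ on $\{\bb\le\rho\}$ and $v=0$ on $\{\bb\ge\rho+1\}$. We call $\{\rho\le B\le\rho+1\}$ the \emph{shell}, and write $\approx$ for equality up to a term that tends to zero as $\rho\to\infty$.

A product of two quantities from Lemma~\ref{lem:decay} is $O(\omega e^{-6b/5})$ on the end. The density of $\mu$ is $e^b$, and volume grows polynomially. Therefore
\begin{equation}\label{eq:quadratic}
 \Av\bigl[B\,|f_1||f_2|\,\mathbf 1_{\{B\ge\rho\}}\bigr]\approx0
\end{equation}
for any two such quantities $f_1,f_2$. Terms that are linear in these quantities cannot be discarded in this way.

\subsection{Vanishing of the soliton quantities}
Call $f$ \emph{null} if $\Av[|f|\mathbf 1_{\{B\le\rho\}}]=0$ for every $\rho$. If $|f|^2$ is null and each $|f|^{1/2}\mathbf 1_{\{B\le\rho\}}$ is tame, then $f$ is null by H\"older's inequality.

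\begin{proposition}\label{prop:null}
The quantities $E$, $U$ and $Z$ are null.
\end{proposition}
\begin{proof}
\emph{The flux of $E$.}
Let $S$ be a symmetric two-tensor on $N_0$, supported in the shell, with $|S|+|\nabla S|\le C\rho$. By \eqref{eq:U}, up to terms covered by \eqref{eq:quadratic},
\[
 -\tfrac12\partial_*\ip SD=\ip{\Phi}{F^*S}+\dv_\mu\bigl(S(U,\mathrm dF\,\cdot)\bigr)-\ip{U}{\dv_{\bar\mu}S}.
\]
Now \eqref{eq:rules} gives
\begin{equation}\label{eq:shell}
 \Av\ip{\Phi}{F^*S}\approx\Av\ip{U}{\dv_{\bar\mu}S}.
\end{equation}
Take $S=\nabla^2v$. By \eqref{eq:commute} and Lemma~\ref{lem:volume}, the right side equals $\Av[E\bL v]$. By the Bianchi identity in \eqref{eq:E} and two integrations by parts, the left side is $\approx\frac12\Av[E\bL v]$. Consequently
\begin{equation}\label{eq:flux}
 \Av[E\bL v]\approx0.
\end{equation}

\emph{The tensor $\Phi$ on the end.}
For a large fixed $b_1$, put $h=1-e^{-(\bb-b_1)/2}$ and $w_0=h_+^3$. We have $\bL h\ge\frac14e^{-(\bb-b_1)/2}$, whereas $E,U,D$ are $O(e^{-3b/5})$. Since $s\mapsto s_+^3$ is convex and $A\ge0$, it follows that
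\[
 Ew_0-2\nabla_Uw_0-\bL w_0+\nabla^2_Dw_0\le0.
\]
Apply \eqref{eq:adjoint} with $f=E$ and $W=vw_0$. In the shell, $W=v+O(e^{-\rho/2})$ in $C^2$. This error is negligible because $\frac12+\frac35>1$. We obtain
\[
 2\Av\bigl[w_0|\Phi|^2\mathbf 1_{\{B\le\rho\}}\bigr]\le-\Av[E\bL v]+o(1).
\]
By \eqref{eq:flux}, $|\Phi|^2\mathbf 1_{\{B\ge b_1+1\}}$ is null. Hence so is $\Phi\mathbf 1_{\{B\ge b_1+1\}}$.

\emph{The function $E$.}
Put $w=u'\ge0$, and let $\pi=\varphi^2g_{S^m}$. The tensor $S=-(w_r/m\eta)\pi$ satisfies $\dv_{\bar\mu}S=\nabla w$ and is allowed in \eqref{eq:shell}. Lemma~\ref{lem:volume} and the previous step give
\[
 \Av[Ew]=\Av[\nabla_Uw]\approx\Av\ip{\Phi}{F^*S}=0.
\]
Since $E\ge0$, the function $E$ is null, and so is $\Psi$. Applying \eqref{eq:adjoint} with $f=\Psi$ and $W=w$ shows that $\Box\Psi$ is null. By \eqref{eq:Psi}, $|\nabla\Psi|^2$ and $(1-\Psi)\Phi$ are null. Then \eqref{eq:E} shows that $(1-\Psi)Z$ is null. The product $\Psi Z$ is null by the Cauchy--Schwarz inequality and Lemma~\ref{lem:integral}. Hence $Z$ is null.

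\emph{The velocity $U$.}
Put $\sigma=\frac12\tr D-\beta$. Equation \eqref{eq:U} and the identity $\ip{U}{\nabla\bb}=Z+\partial_*\beta$ give
\[
 |U|^2=\dv_\mu(\mathrm dF^TU)+\partial_*\sigma-Z+\ip{\Phi}{F^*\bg}.
\]
Multiply by $w(1-\Psi)$ and average. The last two terms contribute zero. In the first two we integrate by parts. Since $\Psi$ and $|\nabla\Psi|^2$ are null, the divergence contributes $\approx-\Av[\nabla_Uw]=-\Av[Ew]=0$. The term $\partial_*\sigma$ contributes
\[
 \approx\Av[w\sigma\,\partial_*\Psi]=\Av[w\sigma\,\Box\Psi]-\Av\ip{\nabla(w\sigma)}{\nabla\Psi}=0.
\]
Thus $(1-\Psi)|U|^2$ is null. As for $Z$, it follows that $U$ is null.
\end{proof}

\section{The averaged identity and rigidity}\label{sec:proof}
We first show that the linear terms in the equation for $D$ cancel against the multiplier $\bg-2\bRic$. We then estimate the remaining terms pointwise.

\subsection{Cancellation at infinity}
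\begin{theorem}[Averaged identity]\label{thm:identity}
We have $\Av\bigl[\ip{\bg-2\bRic}{\Gamma}-\mathcal Q(D)\bigr]=0$.
\end{theorem}
\begin{proof}
Let $W=v\bg-2\nabla^2u$, which equals $\bg-2\bRic$ on $\{\bb\le\rho\}$. Apply \eqref{eq:adjoint} with $f=D$. By \eqref{eq:D} and Proposition~\ref{prop:null},
\[
 \Av\bigl[\ip W\Gamma-\ip{WD}{\bRm(D)}-\tfrac12\ip{\nabla_D^2W}{D}\bigr]
 =-\tfrac12\Av\ip{(\bL+2\bRm)W}{D}.
\]
By \eqref{eq:quadratic}, the left side tends to the quantity in the statement as $\rho\to\infty$. It remains to show that the right side tends to zero. From \eqref{eq:commute},
\[
 \tfrac12\ip{(\bL+2\bRm)W}{D}=\tfrac12(\bL v)\tr D+v\ip{\bRic}{D}-\nabla^2_Dv.
\]
Applying \eqref{eq:adjoint} to $\beta$ gives $\Av[v\ip{\bRic}{D}]\approx-\Av[\beta\bL v]$. We must therefore prove that
\begin{equation}\label{eq:goal}
 \Av[\sigma\bL v-\nabla_D^2v]\approx0,\qquad \sigma=\tfrac12\tr D-\beta.
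\end{equation}

The gradients of $v$ and $\chi_j$ are orthogonal on $N$. Their inner product on $M$ is thus $O(\delta_j\chi_j^0|D|)$, and so $\Av[Lv]=0$. Since $U$ is null, \eqref{eq:chain} gives $\Av[\bL v-\nabla_D^2v]=0$.

The map $F$ is a diffeomorphism over the shell. With $J=\sqrt{\det A}$, it pushes $Je^\beta\mu$ forward to $\bar\mu$ there. Because $\int_{N_0}\bL v\dd\bar\mu=0$, we get $\Av[Je^\beta\bL v]=0$. Subtracting,
\[
 \Av\bigl[(1-Je^\beta)\bL v-\nabla_D^2v\bigr]=0.
\]
Finally, $1-Je^\beta=\sigma+O(|D|^2+\beta^2)$ in the shell. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of the rigidity theorem}
\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Suppose that there are bad cells at arbitrarily early times, and let $\Av$ be the average of Section~\ref{sec:average}. Put
\[
 Y=\frac{\nabla b+\nabla B}{m+1},\qquad \vartheta=(m+1)\alpha,\qquad \xi=\frac{\tr D_0}{m+1}\in[0,1].
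\]
By \eqref{eq:sharp}, $|Y|\le(1+\sqrt P)/(m+1)$. By \eqref{eq:E} and \eqref{eq:chain},
\[
 (m+1)\dv_\mu Y=2-\ip{\bRic}{D}+Z+\nabla_U\bb\ge2-\vartheta\xi+Z+\nabla_U\bb.
\]
Apply \eqref{eq:rules} to $u'|D_0|^2Y$ and let $\rho\to\infty$. Proposition~\ref{prop:null} and \eqref{eq:quadratic} give
\begin{equation}\label{eq:hardy}
 \Av\Bigl[\frac{2-\vartheta\xi}{m+1}|D_0|^2+\nabla_Y|D_0|^2\Bigr]\le0.
\end{equation}

We have $\nabla_Y|D_0|^2=-4\ip{D_0\,\mathrm dF_0}{\nabla_Y\mathrm dF_0}$. Since $D_0\ge0$, Chebyshev's sum inequality gives
\[
 |D_0\,\mathrm dF_0|^2=\tr D_0^2-\tr D_0^3\le(1-\xi)|D_0|^2.
\]
Put $a=\frac{29}{30}(1-2\alpha)$. Lemma~\ref{lem:nine} says that $4|Y|^2/a\le(2-\vartheta)/(m+1)$. Therefore
\[
 a|\nabla\mathrm dF_0|^2+\nabla_Y|D_0|^2\ge-\frac{(2-\vartheta)(1-\xi)}{m+1}|D_0|^2.
\]
Moreover, $\ip{\bg-2\bRic}{\Gamma}\ge(1-2\alpha)|\nabla\mathrm dF|^2$, and $\mathcal Q(D)\le\vartheta|D_0|^2/(m+1)$ by Proposition~\ref{prop:Q}. Note also that
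\[
 (2-\vartheta\xi)-\vartheta-(2-\vartheta)(1-\xi)=2\xi(1-\vartheta).
\]
Adding the identity of Theorem~\ref{thm:identity} to \eqref{eq:hardy}, we conclude that
\[
 \Av\Bigl[\frac{1-2\alpha}{30}|\nabla\mathrm dF|^2+\frac{2\xi(1-\vartheta)}{m+1}|D_0|^2\Bigr]\le0.
\]
Both terms are nonnegative, so $\Av[|\nabla\mathrm dF|^2]=0$. The same integration by parts with the vector field $|D|^2\nabla b$ now gives
\[
 \Av[|D|^2]=-\Av\bigl[\nabla_{\nabla b}|D|^2\bigr]\le C\,\Av[|D|^2]^{1/2}\,\Av[|\nabla\mathrm dF|^2]^{1/2}=0.
\]
This contradicts \eqref{eq:positive}.

Hence there is $t_1$ such that $|D|<\epsilon_0$ for $t\le t_1$. By Lemma~\ref{lem:decay}, $D=0$ for these times. Each $F(\cdot,t)$ is then a local isometry from a complete connected manifold to the simply connected manifold $N$, so it is an isometry. Its tension field vanishes, and \eqref{eq:hmhf} reduces to $\partial_tF=-\nabla\bb\circ F$. Thus $g(t)$ is the steady flow on $N$ for $t\le t_1$. Uniqueness of complete Ricci flows with bounded curvature \cite{CZ} extends this to all $t<T_0$.
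\end{proof}

\end{document}
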